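\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\inv}{^{-1}}
\newcommand{\nov}[1]{(\kern-1.7pt({#1})\kern-1.7pt)}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\trk}{\widetilde{\operatorname{rk}}}
\newcommand{\Dim}{\operatorname{Dim}}
\newcommand{\eu}{\operatorname{eu}}
\renewcommand{\phi}{\varphi}

\numberwithin{equation}{section}
\numberwithin{section}{part}

\begin{document}

\title[Measure equivalence in positive characteristic]
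{Measure equivalence and $\ell^2$-\textsc{Betti} numbers in positive
  characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  Let $G$ and $H$ be measure equivalent groups, each of which
  virtually embeds in a right-angled \textsc{Artin} group. We show
  that their $\ell^2$-\textsc{Betti} numbers over~$\bF_p$ are
  proportional, for every prime~$p$. For groups of finite type these
  numbers are the growth rates of mod~$p$ homology along the system of
  all finite covers. This carries a theorem of \textsc{Gaboriau} into
  positive characteristic. We also show that mod~$p$ homology growth
  vanishes for all arithmetic hyperbolic $5$-manifolds of simplest
  type. The proofs use \textsc{Novikov} rings of graded rings in place
  of \textsc{von Neumann} algebras.
\end{abstract}

\maketitle

\tableofcontents

\part{Measure equivalence in positive characteristic}

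\section{Introduction}

Let $G$ and $H$ be countable groups. A {\it coupling\/} of $G$ and~$H$
is a non-zero standard $\sigma$-finite measure space $(\Omega,m)$ with
commuting, free, measure preserving actions of the two groups, each
having a fundamental domain of finite measure. We denote these
measures by $m(G\backslash\Omega)$ and $m(H\backslash\Omega)$. The
groups are {\it measure equivalent\/} if a coupling exists. For
example, two lattices in the same \textsc{Lie} group are coupled by
\textsc{Haar} measure. The basic numerical invariant is supplied by
the following result:

\begin{theorem}[\textsc{Gaboriau} \cite{Gab}]
  \label{thm:gaboriau}
  For every coupling $(\Omega,m)$ of $G$ and~$H$, and every $n\geq0$,
  the $\ell^2$-\textsc{Betti} numbers satisfy
  \[
    b_n^{(2)}(G)/m(G\backslash\Omega)
    = b_n^{(2)}(H)/m(H\backslash\Omega) \ .
  \]
\end{theorem}

For many groups there are $\ell^2$-\textsc{Betti} numbers over an
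arbitrary field~$k$. Suppose that $G$ is locally indicable. A division
ring containing $kG$, and generated by it, is {\it
  \textsc{Hughes}-free\/} if the following holds for every finitely
generated subgroup $K\leq G$ and every epimorphism
$\phi\colon K\to\bZ$: the powers of an element $g$ with $\phi(g)=1$
are linearly independent over the division subring generated by
$k[\ker\phi]$. Such a division ring $\cD_{kG}$ is unique if it exists
\cite{Hug}. It does exist if $G$ is {\it residually poly-$\bZ$}, that
is, if the poly-(infinite cyclic) quotients of~$G$ separate its
elements \cite[Corollary~1.3]{Jai}. One then sets
\[
  b_n(G;k) = \dim_{\cD_{kG}} H_n(G;\cD_{kG}) \ \in [0,\infty] \ .
\]
These numbers are multiplicative in finite index \cite{Fis}, so the
definition extends to virtually residually poly-$\bZ$ groups on
dividing by the index. For $k=\bQ$ they are the classical numbers
$b_n^{(2)}(G)$, see~\cite{JL}.

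In characteristic~$p$ they carry new information. The right-angled
\textsc{Artin} group $A_L$ of a finite flag complex~$L$ has
\begin{equation}
  \label{eq:raag}
  b_n(A_L;k)=\dim_k \widetilde H_{n-1}(L;k) \ ,
\end{equation}
see \textsc{Avramidi}, \textsc{Okun} and \textsc{Schreve} \cite{AOS1,
  AOS2}, and \textsc{Fisher}, \textsc{Hughes} and
\textsc{Leary}~\cite{FHL}. Moreover, they govern algebraic fibring.
Call a group {\it virtually special\/} if it has a subgroup of finite
index which embeds in some~$A_L$. The next result, which builds on
work of \textsc{Kielak}~\cite{Kie}, holds more generally for virtually
RFRS groups.

\begin{theorem}[\textsc{Fisher} \cite{Fis}]
  \label{thm:fisher}
  Let $G$ be a virtually special group of type $FP_n$ over~$k$, where
  $n \geq 1$. Some subgroup of finite index in~$G$ maps onto~$\bZ$
  with kernel of type $FP_n$ over~$k$ if and only if $b_i(G;k)=0$ for
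  all $i\leq n$.
\end{theorem}

The problem addressed here is whether Theorem~\ref{thm:gaboriau} holds
over~$\bF_p$. Its proof rests on \textsc{von Neumann} dimension, which
is not available in this setting. To our knowledge it has been open
even whether $b_n(\pi_1M;\bF_p)$ is proportional to the volume as $M$
ranges over the closed hyperbolic $5$-manifolds with virtually special
fundamental group.

Our use of graded rings resembles the point of view developed by
\textsc{H\"uttemann} and \textsc{Steers} \cite{HS1,HS2}: arguments
with \textsc{Novikov} rings need only a grading, and the ring in
degree zero may be arbitrary. A $\bZ$-graded ring $R=\bigoplus R_i$ is
placed inside the \textsc{Laurent} series ring $R\nov t$ by
$r_i\mapsto r_it^i$, and its \textsc{Novikov} ring $R_*\nov t$
consists of all series $\sum r_it^i$ with $r_i\in R_i$. We will use
the one-variable form of their theorem.

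\begin{theorem}[\textsc{H\"uttemann} and \textsc{Steers}
  {\cite[Theorem~1.3]{HS1}}]
  \label{thm:hs}
  Suppose that $R$ is strongly $\bZ$-graded, so that $R_iR_j=R_{i+j}$.
  A finite free $R$-complex is homotopy equivalent over~$R_0$ to a
  finite projective complex precisely when it becomes acyclic over
  both $R_*\nov t$ and $R_*\nov{t\inv}$.
\end{theorem}

\section{The main theorem}

From now on $k$ is a countable field. A group is {\it normally
  poly-free\/} if it has a finite series
$1=G_0\leq G_1\leq\dots\leq G_l=G$ of normal subgroups whose factors
$G_i/G_{i-1}$ are free, possibly of infinite rank.

\begin{theorem}
  \label{thm:main}
  Let $G$ and $H$ be countable, virtually residually poly-$\bZ$
  groups, and suppose that $G$ is virtually normally poly-free. For
  every coupling $(\Omega,m)$ of $G$ and~$H$, and every $n\geq0$,
  \[
    b_n(G;k)/m(G\backslash\Omega) = b_n(H;k)/m(H\backslash\Omega) \ .
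  \]
  In particular, this holds for any two measure equivalent virtually
  special groups.
\end{theorem}

No finiteness condition is imposed on the groups, and no integrability
condition on the coupling. To justify the last sentence of the
theorem, note that both hypotheses pass to subgroups. The group $A_L$
is finitely generated and residually torsion-free nilpotent~\cite{DK},
hence residually poly-$\bZ$. It is also normally poly-free
(cf.~\cite{HeSu}). Indeed, for a vertex~$v$ it is an HNN extension of
$A_{L-v}$, and the kernel of the retraction $A_L\to A_{L-v}$
killing~$v$ acts freely on the \textsc{Bass}--\textsc{Serre} tree; now
use induction.

If the second group fibres, no residual hypothesis on it is needed:

\begin{theorem}
  \label{thm:fibred}
  Let $G$ be virtually special. Suppose that $G$ is measure equivalent
  to a group~$H$ which has a finite classifying space, and which maps
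  onto~$\bZ$ with kernel of type $FP$ over~$k$. Then $b_n(G;k)=0$ for
  all~$n$.
\end{theorem}

Both theorems can be read as statements about ordinary homology. If
$G$ is virtually residually poly-$\bZ$ and of type $FP_{n+1}$ over~$k$
then
\begin{equation}
  \label{eq:growth}
  b_n(G;k) = \lim_{N} \frac{\dim_k H_n(N;k)}{[G:N]} \ ,
\end{equation}
the limit being taken over the directed set of {\it all\/} normal
subgroups of finite index (Corollary~\ref{cor:growth}; see
\cite{AOS2,FHL} for closely related formul\ae).

As a first illustration, \eqref{eq:raag} shows that the reduced
\textsc{Betti} numbers of~$L$, over all prime fields at once, are
determined up to a common factor by the measure equivalence class
of~$A_L$. Thus if $L$ triangulates the real projective plane and $L'$
is acyclic, then $A_L$ and~$A_{L'}$ are not measure equivalent,
although all their classical $\ell^2$-\textsc{Betti} numbers vanish.

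The second illustration concerns hyperbolic manifolds. It applies to
all arithmetic manifolds of simplest type, since their fundamental
groups are virtually special~\cite{BHW}.

\begin{corollary}
  \label{cor:hyperbolic}
  Let $M$ be a hyperbolic $d$-manifold of finite volume with virtually
  special fundamental group, and let $p$ be a prime.
  \begin{enumerate}
  \item The ratio $b_n(\pi_1M;\bF_p)/\mathrm{vol}(M)$ depends only on
    $d$, $n$ and~$p$.
  \item If $d=5$ then $b_n(\pi_1M;\bF_p)=0$ for all~$n$, and some
    subgroup of finite index in $\pi_1M$ maps onto~$\bZ$ with kernel
    of type $FP$ over~$\bF_p$.
  \end{enumerate}
\end{corollary}

\begin{proof}
  For (1), apply Theorem~\ref{thm:main} to \textsc{Haar} measure on
  $\mathrm{Isom}(\mathbb H^d)$. For~(2), \textsc{Italiano},
  \textsc{Martelli} and \textsc{Migliorini}~\cite{IMM} construct a
  cusped hyperbolic $5$-manifold of finite volume which fibres over
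  the circle, the fibre being the interior of a compact aspherical
  manifold. Apply Theorem~\ref{thm:fibred} with $H$ its fundamental
  group, and then Theorem~\ref{thm:fisher} with $n=5$.
\end{proof}

The proof of~(2) works in any dimension in which one such fibred
manifold exists; fibred examples in dimension~$7$ are the subject of a
recent preprint of \textsc{Guo}~\cite{Guo}. Some geometric input is
needed, since there are closed aspherical $7$-manifolds with word
hyperbolic fundamental group and non-zero mod~$p$ homology
growth~\cite{AOS2}. We do not claim that $M$ itself virtually fibres.
Nor do we treat arbitrary residually finite groups, or arbitrary
residual chains in~\eqref{eq:growth}.

\subsection*{Structure of the paper}

The task is to find a substitute for \textsc{von Neumann} dimension on
the ring of an orbit equivalence relation. In Part~\ref{part:extend}
we show that an invariant rank function on the degree-zero part of a
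crossed product extends to the whole ring if the grading group is
normally poly-free. The induction works because the degree-zero ring
is unrestricted. The construction combines the bivariant dimension of
\textsc{Li}~\cite{Li} with the formalism of \textsc{Bowen}'s
$f$-invariant \cite{Bow1,Bow2}.

In Part~\ref{part:novikov} we show that a rank function on~$kG$ which
is unchanged by passage to \textsc{Novikov} rings is the rank
over~$\cD_{kG}$. The induction on complexity used there is due to
\textsc{Hughes}~\cite{Hug} and to \textsc{Dicks}, \textsc{Herbera} and
\textsc{S\'anchez}~\cite{DHS}. It was applied to rank functions in
characteristic zero by \textsc{Jaikin-Zapirain} and
\textsc{L\'opez-\'Alvarez}~\cite{JL}, and the idea of improving a rank
function by twisting it along quotients appears in~\cite{Jai}.

Part~\ref{part:me} completes the proofs. The measurable comparison of
resolutions follows \textsc{Gaboriau}, in the algebraic spirit of
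\textsc{Sauer}~\cite{Sau} and \textsc{Thom}~\cite{Tho}. Crossed
products of this kind are used in~\cite{LLMSU} to obtain upper bounds
for homology growth.

\section{Rank functions}

Rings are unital, modules are left modules, and matrices act on row
vectors from the right.

\begin{definition}
  A (\textsc{Sylvester}) {\it rank function\/} on a ring~$R$ assigns a
  real number $\rk A\geq0$ to each matrix~$A$ over~$R$, such that
  $\rk 0=0$, $\rk 1=1$, and
  \begin{gather*}
    \rk(AB)\leq\min(\rk A,\rk B) \ , \\
    \rk\begin{pmatrix}A&C\\0&B\end{pmatrix} \geq
    \rk\begin{pmatrix}A&0\\0&B\end{pmatrix} = \rk A+\rk B \ .
  \end{gather*}
\end{definition}

The usual block matrix manipulations give $\rk(A+B)\leq\rk A+\rk B$
and the \textsc{Frobenius} inequality
\begin{equation}
  \label{eq:frobenius}
  \rk(AB)+\rk(BC)\leq\rk(ABC)+\rk B \ .
\end{equation}
The rank functions on~$R$ form a convex set, which is compact under
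pointwise convergence. A division ring has only the usual rank
function. We need three standard facts.

\begin{itemize}
\item[(R1)] The formula $\dim(R^n/R^mA)=n-\rk A$ gives a bijection
  between rank functions and {\it dimension functions}. These are the
  non-negative isomorphism invariants of finitely presented modules
  which are additive on direct sums, have $\dim R=1$, and satisfy
  \[
    \dim M_3\leq\dim M_2\leq\dim M_1+\dim M_3
  \]
  whenever $M_1\to M_2\to M_3\to0$ is exact. See
  \cite[Chapter~7]{Sch} or~\cite{Li}.
\item[(R2)] A rank function extends to the universal localisation
  of~$R$ at any set of elements of rank~$1$. See
  \cite[Theorem~7.4]{Sch}, and \cite{Li} for a proof in the
  real-valued setting.
\item[(R3)] Let $R\to U$ be a ring homomorphism. The {\it division
    closure\/} of~$R$ is the smallest subring of~$U$ which contains
  the image of~$R$ and is closed under taking inverses, where these
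  exist in~$U$. For each $x$ in the division closure there are a
  matrix $A$ over~$R$ and invertible matrices $P$, $Q$ over~$U$ with
  $x\oplus I=PAQ$. This is \textsc{Cramer}'s rule \cite[\S7.1]{Coh}.
\end{itemize}

We call a ring with a rank function {\it closed\/} if every element of
rank~$0$ is zero, and every element of rank~$1$ is a unit.

\begin{lemma}
  \label{lem:closed}
  Every ring with a rank function admits a rank preserving
  homomorphism to a closed ring. If $U$ is closed and $e\in U$ is a
  non-zero idempotent, then $eUe$ with the rank function $\rk/\rk(e)$
  is closed.
\end{lemma}

\begin{proof}
  Invert all elements of rank~$1$ using~(R2), repeat countably often,
  and divide the direct limit by the ideal of elements of rank~$0$.
  For the second statement let $a\in eUe$. The matrices $a+(1-e)$ and
  $a\oplus(1-e)$ factor through each other, so they have the same
  rank. If $\rk a=\rk e$, this rank is~$1$. Then $a+(1-e)$ is a unit
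  commuting with~$e$, and $a$ is a unit of~$eUe$.
\end{proof}

\part{Invariant rank functions extend to crossed products}
\label{part:extend}

\section{Relative dimension}

Let $R$ be a ring with a rank function. We recall the bivariant
dimension of~\cite{Li}. For a finitely generated submodule~$V$ of a
finitely presented module~$N$ put $h_N(V)=\dim N-\dim N/V$. If
$f\colon N\to N'$ is a map of finitely presented modules, there is an
exact sequence
\[
  N\to N'\oplus N/V\to N'/fV\to0 \ ,
\]
and so $h_{N'}(fV)\leq h_N(V)$.

For a finitely generated submodule~$V$ of an arbitrary module~$N$,
define $h_N(V)$ as the infimum of the numbers $h_{N'}(V')$, where $N'$
is finitely presented, $V'$ is finitely generated, and some map
$N'\to N$ takes $V'$ onto~$V$. Write $N$ as a direct limit of finitely
presented modules~$N_\lambda$, and lift generators of~$V$ to obtain
compatible submodules~$V_\lambda$ for large~$\lambda$. Any map
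$N'\to N$ as above factors through some~$N_\lambda$ in such a way that
$V'$ is taken onto~$V_\lambda$. Hence
$h_N(V)=\lim h_{N_\lambda}(V_\lambda)$.

For any submodule $W\subseteq N$ we write
$h_N(V|W)=h_{N/W}\big((V+W)/W\big)$. We omit the subscript when $N$ is
understood.

\begin{lemma}
  \label{lem:h}
  Let $V\subseteq N$ and $V'\subseteq N'$ be finitely generated.
  \begin{enumerate}
  \item For every map $f\colon N\to N'$ we have
    $0\leq h_{N'}(fV)\leq h_N(V)$. In particular, $h(V|W)$ decreases
    as $W$ increases.
  \item If $W$ is finitely generated then $h(V+W)=h(W)+h(V|W)$.
  \item If $W$ is the union of an increasing sequence of
    submodules~$W_n$, then $h(V|W)=\lim h(V|W_n)$.
  \item $h_{N\oplus N'}(V\oplus V')=h_N(V)+h_{N'}(V')$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Statement (1) is immediate from the definition. Statements (2)
  and~(4) are clear for finitely presented modules and pass to the
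  limit. For~(3), consider a map from a finitely presented module
  to~$N/W$ which takes a finitely generated submodule onto the image
  of~$V$. It lifts to a map to some~$N/W_n$ with the same property.
  This gives one inequality, and (1) gives the other.
\end{proof}

For finitely generated $V,W\subseteq N$ set
\[
  I(V,W)=h(V)+h(W)-h(V+W)=h(V)-h(V|W) \ .
\]
This quantity is symmetric, non-negative, and increasing in each
variable.

\section{An \textsc{Euler} characteristic}

A {\it crossed product\/} of $R$ by a group~$G$ is a $G$-graded ring
$S=\bigoplus_{g\in G}S_g$ with $S_1=R$ such that each $S_g$ contains a
unit. A rank function on~$R$ is {\it invariant\/} if it is preserved
by conjugation with homogeneous units.

In this section $S$ is a crossed product of~$R$ by a free group~$F$
with a finite basis~$B$ of cardinality~$r$, and $R$ carries an
invariant rank function. Let $N$ be an $S$-module. For a finitely
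generated $R$-submodule $V\subseteq N$ we write $gV=S_gV$. A unit
in~$S_g$ acts on~$N$ as a bijection which takes $V$ to~$gV$ and is
semilinear with respect to a rank preserving automorphism of~$R$.
Hence $h(gV)=h(V)$. Define
\begin{equation}
  \label{eq:eu}
  \begin{aligned}
    \eu(V)&=h(V)-\sum_{s\in B}I(V,sV)\\
          &=(1-2r)\,h(V)+\sum_{s\in B}h(V+sV) \ .
  \end{aligned}
\end{equation}
This may be thought of as the \textsc{Euler} characteristic of a
finite piece of a canonical resolution, like that of~\cite{HS2} but
with the torus replaced by a wedge of circles. With entropy in place
of~$h$ it is \textsc{Bowen}'s function~$F$, and the arguments of this
section are modelled on \cite{Bow1,Bow2}.

\begin{lemma}
  \label{lem:move}
  Let $V_0\subseteq V$ be finitely generated, let $s\in B\cup B\inv$,
  and put $V'=V+sV_0$. Then
  \[
    h(V')-I(V',sV')\leq h(V)-I(V,sV) \quad\text{and}\quad
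    \eu(V')\leq\eu(V) \ .
  \]
\end{lemma}

\begin{proof}
  We have $V'+sV'=V+sV+s^2V_0$. By Lemma~\ref{lem:h},
  \[
    h(V'+sV')-h(V+sV)\leq h(s^2V_0|sV)=h(sV_0|V)=h(V')-h(V) \ .
  \]
  This is the first inequality, as $h(V)-I(V,sV)=h(V+sV)-h(V)$. The
  second follows because $I(V,sV)=I(V,s\inv V)$, and the other terms
  $I(V,s'V)$ in~\eqref{eq:eu} increase with~$V$.
\end{proof}

\begin{definition}
  For a finitely generated $S$-submodule $M\subseteq N$ let
  \[
    \chi_N(M)=\inf_V\eu(V)\ \in[-\infty,\infty) \ ,
  \]
  where $V$ ranges over the finitely generated $R$-submodules with
  $SV=M$.
\end{definition}

We write $V^{(n)}$ for the sum of the modules~$gV$ with $g$ of word
length at most~$n$.

\begin{lemma}
  \label{lem:chi}
  The function $\chi$ has the following properties.
  \begin{enumerate}
  \item If $SV=M$ then $\chi_N(M)=\lim_n\eu(V^{(n)})$.
  \item $\chi_{N\oplus N'}(M\oplus M')=\chi_N(M)+\chi_{N'}(M')$.
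  \item If $M_1\subseteq M_2\subseteq N$, with $M_1$ and $M_2$
    finitely generated, then
    \[
      \chi_N(M_2)\leq\chi_N(M_1)+\chi_{N/M_1}(M_2/M_1) \ .
    \]
  \item $\chi_N(M)$ does not depend on the basis~$B$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) Suppose that also $SW=M$. Choose $l$ with $V\subseteq W^{(l)}$,
  and let $n$ be so large that $W^{(l)}\subseteq V^{(n)}$. We pass
  from $W$ to~$W^{(l)}$ by adding the modules~$gW$ one at a time, in
  order of length. We then pass to~$V^{(n)}$ by adding the
  modules~$gV$ in the same way. Each step has the form considered in
  Lemma~\ref{lem:move}. Thus $\eu(V^{(n)})\leq\eu(W)$ for all
  large~$n$.

  (2) This follows from (1) and Lemma~\ref{lem:h}~(4).

  (3) Let $SW=M_1$ and $SV=M_2$. By Lemma~\ref{lem:h}~(2),
  \begin{multline*}
    \eu(V+W^{(n)})=\eu(W^{(n)})+(1-2r)\,h(V|W^{(n)})\\
    +\sum_{s\in B}h(V+sV\,|\,W^{(n)}+sW^{(n)}) \ .
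  \end{multline*}
  The left-hand side is at least $\chi_N(M_2)$. By (1) and
  Lemma~\ref{lem:h}~(3) the right-hand side tends to
  $\chi_N(M_1)+\eu(\bar V)$, where $\bar V$ is the image of~$V$
  in~$N/M_1$. Now replace $V$ by~$V^{(l)}$ and let $l\to\infty$.

  (4) Permuting or inverting basis elements does not change~$\eu$. Let
  $\eu'$ be defined using the basis in which $b$ is replaced by~$ab$,
  for distinct $a,b\in B$, and put $V'=V+aV$. Then
  \[
    I(V',abV')\geq I(aV,abV)=I(V,bV) \ .
  \]
  Together with the first inequality of Lemma~\ref{lem:move} for
  $s=a$, and monotonicity of the remaining terms, this gives
  $\eu'(V')\leq\eu(V)$. So none of these \textsc{Nielsen} moves
  increases~$\chi$. Any basis can be reached from any other by such
  moves.
\end{proof}

For a finitely presented $S$-module~$M$ we now put
\[
  \Dim M=\sup_{f\colon M\to N}\chi_N(fM) \ ,
\]
the supremum being taken over all $S$-linear maps with source~$M$. The
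definition imitates the inner rank over a free group algebra,
cf.~\cite{Coh,Sch}.

\begin{proposition}
  \label{prop:Dim}
  The function $\Dim$ is a dimension function for~$S$. The associated
  rank function extends the given one on~$R$.
\end{proposition}

\begin{proof}
  Taking $f=0$ shows that $\Dim M\geq0$. Since $\eu(V)\leq h(V)$, the
  number of generators of~$M$ is an upper bound for $\Dim M$.

  Let $M_1\xrightarrow{i}M_2\to M_3\to0$ be exact. Clearly
  $\Dim M_3\leq\Dim M_2$. A map $f\colon M_2\to N$ induces maps
  $M_1\to N$ and $M_3\to N/fiM_1$, so Lemma~\ref{lem:chi}~(3) yields
  $\Dim M_2\leq\Dim M_1+\Dim M_3$. In particular $\Dim$ is subadditive
  on direct sums. It is superadditive by Lemma~\ref{lem:chi}~(2).

  It remains to show that $\Dim M=\dim V$ for $M=S\otimes_RV$, where
  $V$ is a finitely presented $R$-module. For every $f\colon M\to N$
  we have
  \[
    \chi_N(fM)\leq\eu(fV)\leq h_N(fV)\leq\dim V \ .
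  \]
  For the reverse inequality take $f$ to be the identity of
  $M=\bigoplus_g gV$. For a finite set $T\subseteq F$,
  Lemma~\ref{lem:h}~(4) gives
  $h\big(\bigoplus_{g\in T}gV\big)=|T|\dim V$. If $T$ is the ball of
  radius~$n$ we obtain
  \[
    \eu(V^{(n)})=\Big(|T|-\sum_{s\in B}|T\cap sT|\Big)\dim V=\dim V \ ,
  \]
  because the bracket is the \textsc{Euler} characteristic of a finite
  tree. Thus $\chi_M(M)=\dim V$ by Lemma~\ref{lem:chi}~(1).
\end{proof}

\section{From free groups to poly-free groups}

\begin{theorem}
  \label{thm:extend}
  Let $S$ be a crossed product of~$R$ by a normally poly-free
  group~$G$. Every invariant rank function on~$R$ extends to a rank
  function on~$S$.
\end{theorem}

\begin{proof}
  For $K\leq G$ write $S_K=\bigoplus_{g\in K}S_g$. Suppose first that
  $G$ is free, of any rank. Its finitely generated free factors form a
  directed set with union~$G$. For each such factor~$F$,
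  Proposition~\ref{prop:Dim} provides a rank function $\rk_F$
  on~$S_F$, which involves no choice by Lemma~\ref{lem:chi}~(4).

  Let $F\leq F'$ be two such factors. Then $F$ is a free factor
  of~$F'$, so a basis of~$F$ extends to one of~$F'$. The corresponding
  functions satisfy $\eu'\leq\eu$. Let $A$ be a matrix over~$S_F$,
  with cokernels $M$ over~$S_F$ and $M'$ over~$S_{F'}$. A map
  $M'\to N$ induces a map $M\to N$, and any $V$ which generates the
  image of~$M$ over~$S_F$ generates the image of~$M'$ over~$S_{F'}$.
  Hence $\Dim M'\leq\Dim M$, that is, $\rk_FA\leq\rk_{F'}A$. The limit
  $\lim_F\rk_F$ therefore exists, and is a rank function on~$S$
  extending the given one.

  This construction uses nothing but the grading and the rank function
  on~$R$. So the result is preserved by every automorphism of~$S$
  which permutes the homogeneous components and restricts to a rank
  preserving automorphism of~$R$.

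  In general, let $1=G_0\leq\dots\leq G_l=G$ be a normal series with
  free factors. Suppose that we have an extension to~$S_{G_{i-1}}$
  which is preserved by conjugation with the homogeneous units of~$S$.
  The ring~$S_{G_i}$ is a crossed product of~$S_{G_{i-1}}$ by the free
  group $G_i/G_{i-1}$, and the rank function is invariant. The first
  part of the proof extends it to~$S_{G_i}$. Since $G_{i-1}$ and $G_i$
  are normal in~$G$, the previous paragraph shows that this extension
  is again preserved by conjugation with the homogeneous units of~$S$.
  Induction completes the proof.
\end{proof}

\part{\textsc{Novikov} stability implies integrality}
\label{part:novikov}

\section{\textsc{Novikov} rings}

Fix a non-principal ultrafilter $\mathfrak u$ on~$\bN$. Let $U$ be a
ring with a rank function, and let $U\nov t$ be the ring of
\textsc{Laurent} series in a central variable. For a matrix
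$B=\sum_iB_it^i$ over $U\nov t$ define
\[
  T_\ell(B)=(B_{j-i})_{0\leq i,j<\ell} \qquad\text{and}\qquad
  \trk\, B=\lim_{\ell\to\mathfrak u}\ \frac{\rk T_\ell(B)}{\ell} \ .
\]
If $B$ and $C$ have no terms of degree less than~$-c$, then the matrix
$T_\ell(BC)-T_\ell(B)T_\ell(C)$ is supported in the first $c$ block
rows and the last $c$ block columns. Its rank is thus bounded
independently of~$\ell$. It follows that $\trk$ is a rank function
on~$U\nov t$.

Now let $\rk$ be a rank function on~$kG$, and let $kG\to U$ be a rank
preserving homomorphism. An epimorphism $\phi\colon K\to\bZ$ from a
subgroup $K\leq G$ makes $kK$ a strongly $\bZ$-graded ring. As
in~\cite{HS1,HS2} we record degrees by means of~$t$, and obtain a
homomorphism
\[
  \theta\colon kK\to U\nov t \ ,\qquad g\mapsto g\,t^{\phi(g)} \ ,
\]
which factors through the \textsc{Novikov} ring $(kK)_*\nov t$.

\begin{definition}
  The rank function $\rk$ on~$kG$ is {\it $\phi$-stable\/} if
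  $\trk\,\theta(A)=\rk A$ for every matrix~$A$ over~$kK$.
\end{definition}

This condition does not depend on~$U$, and it is preserved by convex
combinations.

\begin{lemma}
  \label{lem:hf-stable}
  If $\cD_{kG}$ exists, then the rank over $\cD_{kG}$ is $\phi$-stable
  for every finitely generated $K\leq G$ and every epimorphism
  $\phi\colon K\to\bZ$.
\end{lemma}

\begin{proof}
  Let $D$ be the division subring generated by $k[\ker\phi]$, and let
  $\phi(g)=1$. By \textsc{Hughes}-freeness, $E=\bigoplus_iDg^i$ is a
  skew \textsc{Laurent} polynomial ring, and $\theta$ extends to an
  injection $E\to\cD_{kG}\nov t$. Both $\rk$ and $\trk\circ\theta$
  take the value~$1$ on non-zero elements of~$E$. By the Euclidean  algorithm, every matrix over~$E$ is equivalent to a diagonal one.
\end{proof}

\section{Rational expressions}

\begin{theorem}
  \label{thm:division}
  Let $kG\to U$ be a homomorphism to a closed ring. Suppose that every
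  non-trivial finitely generated subgroup $K\leq G$ admits an
  epimorphism $\phi\colon K\to\bZ$ for which the induced rank function
  on~$kG$ is $\phi$-stable. Then the division closure of~$kG$ in~$U$
  is a division ring.
\end{theorem}

In preparation we assign ordinals to the elements of the division
closure. In this section $\oplus$ and $\otimes$ denote the natural sum
and product of ordinals. These operations are commutative, associative
and distributive. They are strictly monotone, except for
multiplication by~$0$. The ordinals below $\omega^{\omega^\alpha}$ are
closed under both operations, and $\omega^{\omega^\alpha}>\alpha$ for
$\alpha<\varepsilon_0$.

An {\it expression\/}~$a$, with its {\it value\/} $|a|\in U$ and its
{\it weight\/} $w(a)<\varepsilon_0$, is defined recursively; the value
is always the evident one.
\begin{itemize}
\item The symbol $0$ is an expression of weight~$0$. For
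  $\lambda\in k^\times$ and $g\in G$, the symbol $\lambda g$ is an
  expression of weight~$1$.
\item If $a$ and $b$ are expressions then so are $a+b$ and~$ab$, with
  weights $w(a)\oplus w(b)$ and $w(a)\otimes w(b)$.
\item If $a$ is an expression and $|a|$ is a unit, then $a\inv$ is an
  expression of weight $\omega^{\omega^{w(a)}}$.
\end{itemize}
The values of expressions make up the division closure, and
expressions of weight~$0$ have value~$0$.

An expression is {\it normal\/} if it is built from scalars
$\lambda\in k^\times$ by the operations $a+bg$, $ab$ and~$a\inv$. The
elements $g\in G$ used in the first operation are its {\it labels}.
Normal expressions have positive weight. Conjugating all labels by~$g$
preserves the weight and conjugates the value by~$g$.

\begin{lemma}
  \label{lem:normal}
  For every expression $a$ of positive weight there are a normal
  expression~$a'$ and $g\in G$ with $|a|=|a'|g$ and $w(a')\leq w(a)$.
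\end{lemma}

\begin{proof}
  Discard summands of weight~$0$, and use induction on the
  construction of~$a$ together with the identities
  \begin{gather*}
    xg+yh=(x+y\,hg\inv)\,g \ ,\qquad xg\,yh=x\,(gyg\inv)\,gh \ ,\\
    (xg)\inv=(g\inv xg)\inv g\inv \ . \qedhere
  \end{gather*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:division}]
  We show by induction on the weight that the value of an
  expression~$a$ is zero or a unit. By Lemma~\ref{lem:normal} we may
  assume that $a$ is normal. Let $K$ be the subgroup generated by its
  labels. If $K=1$ then $|a|\in k$, and we are done. Otherwise choose
  $\phi\colon K\to\bZ$ as in the hypothesis.

  Let $b$ be one of the normal expressions from which $a$ is built,
  possibly $a$ itself; note that $w(b)\leq w(a)$. We denote by
  $b^\theta$ the result of evaluating~$b$ in~$U\nov t$ by means
  of~$\theta$, provided the required inverses exist. In that case the
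  pair $(|b|,b^\theta)$ lies in the division closure of~$kK$ in
  $U\times U\nov t$. By (R3) and $\phi$-stability,
  \begin{equation}
    \label{eq:same-rank}
    \trk\,b^\theta=\rk|b| \ .
  \end{equation}

  Call $b$ {\it flat\/} if all its labels lie in $\ker\phi$. We claim
  that $b^\theta$ is defined, and that $b^\theta=\sum_i|b_i|\,t^i$ for
  certain expressions~$b_i$, of weight~$0$ for $i\ll0$, with the
  following properties:
  \begin{enumerate}
  \item[(i)] $\bigoplus_{i\in J}w(b_i)\leq w(b)$ for every finite set
    $J\subset\bZ$;
  \item[(ii)] if $b$ is flat then $b_0=b$ and $b_i=0$ for $i\neq0$,
    while if $b$ is not flat then $w(b_i)<w(b)$ for all~$i$.
  \end{enumerate}
  This is clear for flat~$b$. For the remaining~$b$ we use induction
  on the construction, which leads to three cases.

  \smallskip

  {\it Sums.} If $b=c+dg$ put $b_i=c_i+d_{i-\phi(g)}\,g$. Then (i)
  holds. An equality $w(b_i)=w(b)$ would force $w(c_i)=w(c)$ and
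  $w(d_{i-\phi(g)})=w(d)$. Then $c$ and $d$ would be flat and
  $i=i-\phi(g)=0$, so that $b$ would be flat.

  \smallskip

  {\it Products.} If $b=cd$ put $b_i=\sum_jc_jd_{i-j}$, omitting terms
  of weight~$0$; this is a finite sum. Then (i) follows from
  distributivity. One factor is not flat, say~$c$. Let $\gamma<w(c)$
  bound the weights of the finitely many~$c_j$ occurring in~$b_i$.
  Then $w(b_i)\leq\gamma\otimes w(d)<w(b)$, by~(i) for~$d$.

  \smallskip

  {\it Inverses.} If $b=c\inv$ then $c$ is not flat, and
  $c^\theta\neq0$ by~\eqref{eq:same-rank}. Let $|c_m|$ be the first
  non-zero coefficient of~$c^\theta$. As $w(c_m)<w(c)\leq w(a)$, it is
  a unit by the induction on weights. So $c^\theta$ is inverted by a
  geometric series. Each coefficient of the inverse is the value of a
  finite sum of products of the expressions $\pm1$, $c_m\inv$
  and~$c_j$. All of these have weight less than
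  $w(b)=\omega^{\omega^{w(c)}}$, and this gives both (i) and~(ii).

  \smallskip

  The claim is established. The expression $a$ is not flat, since its
  labels generate~$K$. If $|a|\neq0$ then $\rk|a|>0$, so
  $a^\theta\neq0$ by~\eqref{eq:same-rank}. The first non-zero
  coefficient of~$a^\theta$ is a unit, by (ii) and the induction on
  weights. Hence $a^\theta$ is a unit, and $\rk|a|=1$
  by~\eqref{eq:same-rank}. As $U$ is closed, $|a|$ is a unit.
\end{proof}

\begin{corollary}
  \label{cor:unique}
  If, in the situation of Theorem~\ref{thm:division}, the ring
  $\cD_{kG}$ exists, then the division closure of~$kG$ in~$U$ is
  isomorphic to~$\cD_{kG}$ over~$kG$.
\end{corollary}

\begin{proof}
  Let $\rk_0$ and $\rk_1$ be the rank functions on~$kG$ induced from
  $U$ and from~$\cD_{kG}$. By Lemmas \ref{lem:hf-stable}
  and~\ref{lem:closed}, Theorem~\ref{thm:division} applies to every
  convex combination of the two. All these combinations are therefore
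  integer-valued, which forces $\rk_0=\rk_1$. A division ring
  generated by a homomorphic image of~$kG$ is determined by the set of
  square matrices over~$kG$ which become singular in it
  \cite[\S7.2]{Coh}.
\end{proof}

\section{Finite quotients}

Let $K\leq G$. An epimorphism $\phi\colon K\to\bZ$ is {\it
  continuous\/} if for every $\ell\geq1$ there is a normal
subgroup~$N$ of finite index in~$G$ with
$\phi(K\cap N)\subseteq\ell\bZ$. This always holds if $K=G$.

\begin{lemma}
  \label{lem:continuous}
  If $G$ is residually poly-$\bZ$, then every non-trivial subgroup
  $K\leq G$ admits a continuous epimorphism onto~$\bZ$.
\end{lemma}

\begin{proof}
  The image $\bar K$ of $K$ in some poly-$\bZ$ quotient~$P$ of~$G$ is
  non-trivial. It is poly-$\bZ$, and so maps onto~$\bZ$. The preimage
  of~$\ell\bZ$ has finite index in~$\bar K$. By \textsc{Mal'cev}'s
  theorem it is, like every subgroup of a polycyclic group, closed in
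  the profinite topology of~$P$. Hence it contains $\bar K\cap P_0$
  for some normal subgroup~$P_0$ of finite index in~$P$.
\end{proof}

Let $\pi\colon G\to Q$ be an epimorphism onto a finite group, and let
$\lambda$ be the regular matrix representation of~$Q$ over~$k$. The
{\it twist\/} of a rank function $\rk$ on~$kG$ is the rank function
\[
  \rk^\pi\Big(\sum_gA_g\,g\Big)
  =\frac1{|Q|}\rk\Big(\sum_g\big(A_g\otimes\lambda(\pi g)\big)\,g\Big) \ ,
\]
where the $A_g$ are matrices over~$k$.

\begin{proposition}
  \label{prop:twist}
  Let $(\rk_j)$ be a net of rank functions on~$kG$. Let $(\pi_j)$ be
  epimorphisms from~$G$ onto finite groups, whose kernels are
  eventually contained in any given subgroup of finite index. Then
  every cluster point $\rk$ of the net $(\rk_j^{\pi_j})$ is
  $\phi$-stable for all continuous~$\phi$.
\end{proposition}

\begin{proof}
  Let $A=\sum_{g\in K}A_g\,g$, and let $\sigma$ be the cyclic
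  permutation matrix of size~$\ell$. Put
  $A[\ell]=\sum_g(A_g\otimes\sigma^{\phi(g)})\,g$. For large~$j$ the
  representation $\sigma^\phi$ factors through $\pi_j(K)$. The
  restriction of~$\lambda$ to this group is free, so
  $\sigma^\phi\otimes\lambda$ is isomorphic, as a representation
  of~$K$, to the sum of $\ell$ copies of~$\lambda$. Conjugating by the
  corresponding matrix over~$k$ gives
  $\rk_j^{\pi_j}A[\ell]=\ell\cdot\rk_j^{\pi_j}A$. Consequently
  $\rk A[\ell]=\ell\cdot\rk A$ for all~$\ell$. The block circulant
  matrix $A[\ell]$ differs from $T_\ell(\theta A)$ in a number of
  blocks which is bounded independently of~$\ell$. Hence
  $\trk\,\theta(A)=\rk A$.
\end{proof}

\begin{corollary}
  \label{cor:growth}
  Formula~\eqref{eq:growth} holds for every virtually residually
  poly-$\bZ$ group of type $FP_{n+1}$ over~$k$.
\end{corollary}

\begin{proof}
  We may pass to a subgroup of finite index, and assume that $G$ is
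  residually poly-$\bZ$. Let $\rk$ be induced by the augmentation
  $kG\to k$. By Lemma~\ref{lem:continuous},
  Proposition~\ref{prop:twist} and Corollary~\ref{cor:unique}, the net
  of all twists $\rk^\pi$ has the rank over~$\cD_{kG}$ as its only
  cluster point. By compactness it converges. Apply this to the
  differentials $d_n$ and~$d_{n+1}$ of a free resolution which is
  finitely generated up to degree $n+1$.
\end{proof}

\part{Measure equivalence implies proportionality}
\label{part:me}

\section{The ring of an equivalence relation}
\label{sec:relation}

Let $\cR$ be a measure preserving \textsc{Borel} equivalence relation
with countable classes on a standard probability space $(Z,\mu)$. Null
sets will be ignored. Let $\Lambda(Z)$ be the ring of \textsc{Borel}
functions $a\colon\cR\to k$ such that, for each~$x$, we have
$a(x,y)\neq0$ for only finitely many~$y$. The product is
\[
  (ab)(x,z)=\sum_ya(x,y)\,b(y,z) \ .
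\]
Each \textsc{Borel} set $E\subseteq Z$ determines a diagonal
idempotent~$1_E$. A rank function is {\it normalised\/} if
$\rk1_E=\mu(E)$ for all~$E$.

\begin{lemma}
  \label{lem:exists}
  If $\cR$ is the orbit relation of a free action of a countable,
  normally poly-free group~$G$, then $\Lambda(Z)$ has a normalised
  rank function.
\end{lemma}

\begin{proof}
  Identify $g\in G$ with the characteristic function of the set
  $\{(gy,y)\mid y\in Z\}$. The functions supported on finitely many of
  these sets form a subring $\Lambda_0$. It is a crossed product of
  the ring of measurable functions $Z\to k$ by~$G$. The ring of
  functions has the invariant rank function
  $A\mapsto\int\operatorname{rank}_kA(x)\,d\mu(x)$, which extends
  to~$\Lambda_0$ by Theorem~\ref{thm:extend}.

  Let $A$ be a matrix over $\Lambda(Z)$ with $m$ rows. Call $E$ {\it
    admissible\/} if $1_EA$ has entries in~$\Lambda_0$. There are
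  admissible sets of measure arbitrarily close to~$1$, and
  \[
    |\rk(1_EA)-\rk(1_{E'}A)|\leq m\,\mu(E\mathbin{\triangle}E')
  \]
  for admissible $E$ and~$E'$. So we may define $\rk A$ as the limit
  of $\rk(1_EA)$ as $\mu(E)\to1$.

  Only the product axiom needs an argument. Let $E$ be admissible for
  $A$ and~$AB$, and let $E'$ be admissible for~$B$. Let $T\subset G$
  be the finite set of degrees occurring in~$1_EA$. The matrix
  $1_EAB-(1_EA)(1_{E'}B)$ over~$\Lambda_0$ is unchanged by left
  multiplication with the idempotent of the set $T(Z\setminus E')$.
  Hence
  \[
    \rk(1_EAB)\leq\min\big(\rk(1_EA),\rk(1_{E'}B)\big)
    +m\,|T|\,\mu(Z\setminus E') \ .
  \]
  Let first $\mu(E')\to1$, and then $\mu(E)\to1$.
\end{proof}

For the rest of the paper, $G$ and $H$ are as in
Theorem~\ref{thm:main} or Theorem~\ref{thm:fibred}, and $(\Omega,m)$
is a coupling. The case of finite groups is trivial, so we assume that
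both are infinite. The quotients in Theorem~\ref{thm:main} are
unchanged on passing to subgroups of finite index. We may thus suppose
that $G$ is normally poly-free and residually poly-$\bZ$, and, in the
case of Theorem~\ref{thm:main}, that $H$ is residually poly-$\bZ$.

Let $X\subset\Omega$ be a fundamental domain for~$H$, and let $Y$ be
one for~$G$. The assertion of Theorem~\ref{thm:main} then reads
\begin{equation}
  \label{eq:goal}
  m(X)\,b_n(G;k)=m(Y)\,b_n(H;k) \ .
\end{equation}
After taking the product of~$\Omega$ with a \textsc{Bernoulli} shift,
we may assume that $G\times H$ acts freely. Since \eqref{eq:goal} is
linear in~$m$, ergodic decomposition allows us to assume that the
action is ergodic as well; see~\cite{Fur}. The orbit relation of
$G\times H$ restricts on $X\cong H\backslash\Omega$ to that of a free
measure preserving action of~$G$, and on~$Y$ to that of such an action
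of~$H$.

Choose an integer $q\geq m(Y)/m(X)$. By ergodicity, $Y$ can be
partitioned into $q$ pieces, each of which is carried into~$X$ by a
measure preserving injection that respects orbits. Put
$Z=X\times\{1,\dots,q\}$, with its natural probability measure~$\mu$.
Let $\cR$ be the relation of having first coordinates in the same
$G$-orbit. We have now embedded both $X=X\times\{1\}$ and~$Y$ in~$Z$.
Both sets meet every class, $\cR$ restricts to their respective orbit
relations, and $\mu(X)/\mu(Y)=m(X)/m(Y)$. Writing
$\Lambda=\Lambda(Z)$, we have homomorphisms
\[
  kG\to1_X\Lambda1_X \qquad\text{and}\qquad kH\to1_Y\Lambda1_Y \ .
\]
A normalised rank function on~$\Lambda$ induces rank functions on $kG$
and~$kH$, on dividing by $\mu(X)$ and by~$\mu(Y)$ respectively.

\begin{proposition}
  \label{prop:good-rank}
  There is a normalised rank function on~$\Lambda$ such that the
  induced rank functions on $kG$ and on~$kH$ are $\phi$-stable for all
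  continuous~$\phi$.
\end{proposition}

\begin{proof}
  The ring $\Lambda$ is the ring of $q\times q$ matrices
  over~$\Lambda(X)$, so it has a normalised rank function~$\rho$ by
  Lemma~\ref{lem:exists}. Choose a measurable retraction
  $r\colon Z\to X$ which preserves classes, and define a cocycle
  $c_G\colon\cR\to G$ by $r(x)=c_G(x,y)\,r(y)$. Define
  $c_H\colon\cR\to H$ in the same way, using~$Y$.

  Let $\pi\colon G\to Q$ and $\pi'\colon H\to Q'$ be finite quotients,
  with regular representations $\lambda$ and~$\lambda'$. Sending
  $a\in\Lambda$ to the matrix-valued function
  \[
    (x,y)\mapsto
    a(x,y)\,\lambda\big(\pi c_G(x,y)\big)\otimes
    \lambda'\big(\pi'c_H(x,y)\big)
  \]
  defines a ring homomorphism from~$\Lambda$ to a matrix ring
  over~$\Lambda$. Pull $\rho$ back along it, and divide by $|Q||Q'|$.
  The result is a normalised rank function $\rho_{\pi,\pi'}$. The rank
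  function which it induces on~$kG$ is the twist by~$\pi$ of that
  induced by~$\rho_{1,\pi'}$, where $1$ is the trivial quotient; the
  analogous statement holds for~$kH$. By Proposition~\ref{prop:twist},
  any cluster point of the net $(\rho_{\pi,\pi'})$ has the required
  property.
\end{proof}

We fix such a rank function, together with a rank preserving
homomorphism from~$\Lambda$ to a closed ring~$U$
(Lemma~\ref{lem:closed}).

\section{Comparison of resolutions}

Let $\hat U$ be the completion of~$U$ in the metric $\rk(a-b)$. The
ring structure and the rank function extend to~$\hat U$ by continuity.
The rank of a countable row over~$\hat U$ is defined as the supremum
of the ranks of its finite parts. A row is {\it tame\/} if it is a
limit, in rank, of rows with finite support.

Let $a$ be a tame row, and let $B$ be any matrix of matching size.
Then the series defining the entries of~$aB$ converge, and
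$\rk(aB)\leq\rk a$. If the rows of~$B$ are tame, then $aB$ is tame and
$(aB)C=a(BC)$ for every~$C$. Both assertions are clear when $a$ has
finite support, and follow in general by continuity.

We thus obtain a preadditive category~$\mathcal T$. Its objects are
pairs $(e,I)$ of an idempotent $e\in\hat U$ and a countable set~$I$. A
morphism $(e,I)\to(e',J)$ is an $I\times J$ matrix over $e\hat Ue'$
with tame rows. Composition is written from left to right.

Let $P$ be a free $kG$-resolution of~$k$, with $P_0=kG$ and with
countable bases~$I_n$. Its differentials are row-finite matrices
over~$kG$, so they define a chain complex~$C$ in~$\mathcal T$ with
$C_n=(1_X,I_n)$. In the same way, a free $kH$-resolution~$P'$ defines
a complex~$C'$ with $C'_n=(1_Y,I'_n)$.

\begin{proposition}
  \label{prop:compare}
  The complexes $C$ and $C'$ are chain homotopy equivalent
  in~$\mathcal T$.
\end{proposition}

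\begin{proof}
  Call a countable matrix $(a_{ij})$ over~$\Lambda$ {\it locally
    finite\/} if for each $(i,x)$ there are only finitely many $(j,y)$
  with $a_{ij}(x,y)\neq0$. Such matrices are multiplied by pointwise
  finite sums. Given $i$ and $\epsilon>0$ there is a set~$E$ with
  $\mu(E)<\epsilon$ such that $a_{ij}=1_Ea_{ij}$ for all but finitely
  many~$j$. So locally finite matrices have tame rows, and their
  pointwise product agrees with their product in~$\mathcal T$. It is
  therefore enough to construct chain maps and homotopies which are
  locally finite matrices.

  For a class $O$ of~$\cR$ let $C_n(O)$ be the vector space with basis
  $I_n\times(O\cap X)$, and define $C'_n(O)$ similarly. A locally
  finite matrix amounts to a family of linear maps, one for each
  class, such that the image of the basis vector $(i,x)$ depends
  measurably on~$x$. Since $G$ acts freely and transitively
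  on~$O\cap X$, the complex $C(O)$ is isomorphic to~$P$. Thus it is a
  resolution of~$k$, with augmentation sending each basis vector of
  degree~$0$ to~$1$. The same holds for~$C'(O)$.

  Now carry out the usual inductive construction of augmentation
  preserving chain maps in both directions, and of homotopies between
  their composites and the identities. At each stage, and for each
  basis vector $(i,x)$, one has to choose a preimage of a given cycle
  under a differential, or a preimage of~$1$ under the augmentation.
  Such a preimage exists by exactness. The field~$k$ is countable, and
  $\cR$ is a countable union of graphs of \textsc{Borel} maps, so the
  vectors over the class of~$x$ can be enumerated by countably many
  \textsc{Borel} functions of~$x$. Choosing the first preimage in this
  list makes the construction measurable.
\end{proof}

\section{From homotopy equivalence to \textsc{Betti} numbers}

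For a chain complex $E$ in~$\mathcal T$ put
\[
  \beta_n(E)=\sup\ \rk(zw) \ ,
\]
where $z\colon(1,I)\to E_n$ and $w\colon E_n\to(1,J)$ range over the
morphisms with $I$ and $J$ finite, $zd_n=0$ and $d_{n+1}w=0$.

\begin{lemma}
  \label{lem:beta}
  The number $\beta_n$ is a chain homotopy invariant. If $E$ consists
  of objects $(e,I_n)$ and row-finite matrices over a division subring
  $D\subseteq e\hat Ue$, then $\beta_n(E)=\rk(e)\cdot b$, where $b$ is
  the dimension of the $n$th homology of the corresponding complex of
  $D$-vector spaces.
\end{lemma}

\begin{proof}
  Let $f\colon E\to E'$ and $f'\colon E'\to E$ be chain maps such that
  $ff'$ is homotopic to the identity. If the pair $(z,w)$ is allowed
  for~$E$, then $(zf,f'w)$ is allowed for~$E'$, and $zff'w=zw$. Hence
  $\beta_n(E)\leq\beta_n(E')$, which proves the first assertion.

  A complex of $D$-vector spaces is homotopy equivalent to its
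  homology. For the second assertion we may thus assume that the
  differentials vanish and $|I_n|=b$. Coordinate inclusions and
  projections show that $\beta_n(E)\geq\rk(e)\cdot b$. If $b$ is
  finite then every product $zw$ factors through the $b\times b$
  matrix $\mathrm{diag}(e,\dots,e)$, so equality holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  The ring $1_XU1_X$ is closed by Lemma~\ref{lem:closed}. By
  Proposition~\ref{prop:good-rank} and Lemma~\ref{lem:continuous}, the
  homomorphism $kG\to1_XU1_X$ satisfies the hypothesis of
  Theorem~\ref{thm:division}. Corollary~\ref{cor:unique} shows that it
  factors through~$\cD_{kG}$. Hence
  \begin{equation}
    \label{eq:betaG}
    \beta_n(C)=\mu(X)\,b_n(G;k)
  \end{equation}
  by Lemma~\ref{lem:beta}. For the same reasons
  $\beta_n(C')=\mu(Y)\,b_n(H;k)$. The two numbers agree by
  Proposition~\ref{prop:compare} and Lemma~\ref{lem:beta}, and this
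  is~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibred}]
  Equation~\eqref{eq:betaG} remains valid, so we have to show that
  $\beta_n(C')=0$. Choose $P'$ to be a finite free resolution, and put
  $r_n=|I'_n|$. The given epimorphism $\phi\colon H\to\bZ$ makes $kH$
  strongly $\bZ$-graded. Over the degree-zero ring $k[\ker\phi]$ the
  complex $P'$ is a projective resolution of~$k$, so by hypothesis it
  is homotopy equivalent to a finite projective complex. By
  Theorem~\ref{thm:hs} it becomes acyclic, and hence contractible,
  over $(kH)_*\nov t$.

  Map a contraction to $(1_YU1_Y)\nov t$, and apply $\trk$ to the
  identity $1=d_ns+sd_{n+1}$. Since $\phi$ is continuous,
  Proposition~\ref{prop:good-rank} turns the resulting inequality into
  \[
    \mu(Y)\,r_n\leq\rk d_n+\rk d_{n+1} \ ,
  \]
  with ranks taken in~$U$. Now let $zd_n=0$ and $d_{n+1}w=0$, and
  consider the finite matrices
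  \[
    A=\begin{pmatrix}z\\d_{n+1}\end{pmatrix} \qquad\text{and}\qquad
    B=\begin{pmatrix}w&d_n\end{pmatrix} \ .
  \]
  The products $A\,(w\ \ 1)$ and $\binom z1B$ are block triangular, so
  \[
    \rk A\geq\rk(zw)+\rk d_{n+1} \qquad\text{and}\qquad
    \rk B\geq\rk(zw)+\rk d_n \ .
  \]
  On the other hand $AB=zw\oplus0$. Applying~\eqref{eq:frobenius} with
  middle factor $\mathrm{diag}(1_Y,\dots,1_Y)$ gives
  \[
    \rk A+\rk B\leq\rk(zw)+\mu(Y)\,r_n \ .
  \]
  These inequalities together force $\rk(zw)=0$. Thus $\beta_n(C')=0$,
  and $b_n(G;k)=0$ by Proposition~\ref{prop:compare}.
\end{proof}

\raggedright

\end{document}
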